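\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KO}{\mathrm{KO}}
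\newcommand{\KU}{\mathrm{KU}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\longto}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The telescopic homotopy type of $\K(\ko)$]
{The telescopic homotopy type of the algebraic $K$-theory of real topological $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the $T(2)$-localized algebraic $K$-theory of~$\ko$, as an
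$\bE_\infty$-ring, with the Frobenius fixed points in the localized circle
Tate construction on the norm-one fixed points of Lubin--Tate theory.
There is a similar formula for~$\ku$ at every prime.  The proof rests on a
Beilinson fiber square for $T(n)$-localized algebraic $K$-theory, which we
establish for all $\bE_1$-rings and all heights $n\ge2$.  We also deduce
that the infinite cyclotomic extension of the $T(2)$-local sphere is
$K(2)$-local.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Angelini-Knoll, Ausoni and Rognes~\cite{AKAR} have calculated the homotopy
of $\TC(\ko)$ and $\K(\ko)$ with coefficients in~$A(1)$, a finite
$2$-local spectrum of type~$2$.  Their main theorem exhibits an associated
graded of $A(1)_* \TC(\ko)$ as a free $\bF_2[v_2^4]$-module on
$52$~generators.  The related calculations for complex $K$-theory and
truncated Brown--Peterson spectra \cite{AR02, Aus10, HRW, AK26, Syn26} also
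concern homotopy or syntomic cohomology with fixed finite coefficients.
Here we dispense with both the coefficients and the associated graded, and
identify the whole $v_2$-periodic part of $\K(\ko)$ as an
$\bE_\infty$-ring.

To state the answer, let $B$ be a $T(n)$-local $\bE_\infty$-ring at a
prime~$p$, with trivial action of the circle~$\bT$.  The $p$-th power map
of~$\bT$ induces an endomorphism of $B^{h\bT}$.  It extends naturally to an
$\bE_\infty$-ring endomorphism~$\phi$ of $L_{T(n)}(B^{t\bT})$, and we set
\[
\cP(B) := \eq\bigl( \phi \,,\, \id \colon
	L_{T(n)}(B^{t\bT}) \longto L_{T(n)}(B^{t\bT}) \bigr) \,,
\]
see Definition~\ref{def:P}.  Let $E$ be the height~$2$ Lubin--Tate spectrum
of the Honda formal group over~$\bF_{p^2}$, let $\bG$ be its extended
stabilizer group, and let $\chi \colon \bG \to \bZ_p^\times$ be the
determinant character of Recollection~\ref{rec:cyclotomic}.  Put $\bG^0 =
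\ker\chi$.  For $p=2$ put $\bG^1 = \chi^{-1}\{\pm1\}$, which is the usual
norm-one subgroup.

\begin{thmx}[Theorem~\ref{thm:ko}] \label{thm:A}
For $p=2$ there are equivalences of $\bE_\infty$-rings
\[
L_{T(2)} \TC(\ko) \simeq L_{T(2)} \K(\ko) \simeq L_{T(2)} \K(\KO)
	\simeq \cP(E^{h\bG^1}) \,.
\]
For every prime~$p$ the same holds with $\ku$, $\KU$ and~$\bG^0$ in place
of $\ko$, $\KO$ and~$\bG^1$.
\end{thmx}

The proof does not use the calculations of~\cite{AKAR}.  Those
calculations do give a sharp range in which the unlocalized groups agree
with the model.  The model also yields the Lubin--Tate homology $E^\vee_*
\K(\ko) = \pi_* L_{K(2)}(E \otimes \K(\ko))$.

\begin{thmx}[Theorems~\ref{thm:range} and~\ref{thm:morava}] \label{thm:B}
Let $p=2$.
\begin{enumerate}
\item[(a)] If $V$ is any finite spectrum of type $\ge2$ with cells in
dimensions $\le d$, then
\[
V_k \K(\ko) \cong V_k \TC(\ko) \cong V_k \cP(E^{h\bG^1})
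	\qquad\text{for all $k>d$.}
\]
This range is sharp for $V = A(1)$.
\item[(b)] There are isomorphisms
\[
E^\vee_0 \K(\ko) \cong \Map^c(\bG/\bG^1, E_0)
\quad\text{and}\quad
E^\vee_{-1} \K(\ko) \cong \Map^c(\bG/\bG^1, \cok(\phi-1)) \,,
\]
where $\phi$ acts on $E_0((x))^\wedge_\fm$ by $x \mapsto [2](x)$.  The
$E_0$-module $\cok(\phi-1)$ is pro-free on $1$ and the $x^{-j}$ with
$j\ge1$ and $4 \nmid j$.
\end{enumerate}
\end{thmx}

We deduce Theorem~\ref{thm:A} from a result that holds at all heights
$n\ge2$.

\begin{thmx}[Theorem~\ref{thm:square}] \label{thm:C}
Let $p$ be any prime and let $n\ge2$.  For every $\bE_1$-ring~$A$ there is
a natural pullback square
\[
\xymatrix{
L_{T(n)} \K(A) \ar[r] \ar[d] & L_{T(n)} \K(L_{T(n-1)} A) \ar[d] \\
(L_{T(n)} \THH(A))^{h\bT} \ar[r]
	& L_{T(n)} \bigl( (L_{T(n)} \THH(A))^{t\bT} \bigr) \rlap{\,,}
}
\]
with horizontal fibers $L_{T(n)} \Sigma \THH(A)_{h\bT}$.  Moreover,
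\[
L_{T(n)} \K(L_{T(n-1)} \bS) \simeq \cP(L_{T(n)} \bS)
\]
as $\bE_\infty$-rings.
\end{thmx}

The closest earlier result is due to Devalapurkar and Raksit~\cite{DR}.
They prove the corresponding square for $n=1$, $p$ odd and $A$ connective,
as an analogue of the Beilinson fiber square of~\cite{AMMN22}.  Their proof
uses a description of $\THH(\bZ)$ in terms of the image-of-$J$ spectrum.
Ours uses no calculation of this kind.  We kill $v_n$-periodicity by a
simplicial resolution whose terms are free $\bE_1$-rings on highly
suspended type~$n$ complexes.  By Kuhn's theorem on Tate
constructions~\cite{Kuh04}, the diagonal of such a complex is
equivariantly $T(n)$-locally null.  This implies that the free rings
contribute nothing to the Frobenius fixed points.  The purity theorem
\cite{LMMT24, CMNN24} then gives Theorem~\ref{thm:C}.  The use of $B^{t\bT}$
to detect redshift goes back to Yuan~\cite{Yua26}, and Levy~\cite{Lev}
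expressed $\K(L_{K(1)}\bS)$ in terms of topological cyclic homology.  To
pass from the sphere to topological $K$-theory we use cyclotomic
redshift~\cite{BMCSY25} and the telescope theorem of~\cite{HRW}.

The same methods have a consequence for the telescope conjecture itself.
Let $R_n^f$ be the infinite cyclotomic extension of the $T(n)$-local sphere.
Barthel, Carmeli, Schlank and Yanovski \cite[\S1]{BCSY24} raised the
possibility that $R_n^f$ is $K(n)$-local.  We confirm this for $n=2$.

\begin{thmx}[Theorem~\ref{thm:telescope}] \label{thm:D}
At every prime, $R_2^f$ is $K(2)$-local, hence equivalent to $E^{h\bG^0}$.
Cyclotomic completion of $T(2)$-local spectra therefore coincides with
$K(2)$-localization.
\end{thmx}

Thus the failure of cyclotomic completeness discovered by Burklund, Hahn,
Levy and Schlank~\cite{BHLS} is the only obstruction to the height~$2$
telescope conjecture.

Our results on $\K(\ko)$ identify a homotopy type.  We do not tabulate the
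groups in Theorem~\ref{thm:B}(a), so in particular we do not list the
additive extensions left open in~\cite{AKAR}.  Nor do we determine how the
$K(1)$- and $T(2)$-localizations of $\K(\ko)$ are glued together.

\medskip
\noindent {\bf Organization.}
Section~\ref{sec:fixed} constructs a Frobenius fixed point functor~$\Phi$
on cyclotomic spectra, which specializes to~$\cP$.
Section~\ref{sec:free} shows that $\Phi$ is unchanged by adjoining suitable
free generators.  Section~\ref{sec:square} deduces Theorem~\ref{thm:C}, and
Section~\ref{sec:ko} deduces Theorems~\ref{thm:A} and~\ref{thm:B}.
Theorem~\ref{thm:D} is proved in Section~\ref{sec:telescope}.

\medskip
\noindent {\bf Conventions.}
We fix a prime~$p$ and a height $n\ge1$, and abbreviate
\[
L := L_{T(n)} \,, \qquad X \hot Y := L(X \otimes Y) \,, \qquad
s := \tau_{\ge0} L\bS \,.
\]
Colimits of $T(n)$-local spectra are formed in $\Sp_{T(n)}$.  The
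functor~$L$ inverts $p$-adic equivalences, and it annihilates bounded above
spectra and $T(n-1)$-local spectra.  Finite spectra of positive type are
taken to be $p$-power torsion, and $DV$ is the dual of~$V$.

Group actions on spectra are Borel actions.  Let $\rho \colon \bT \to \bT$
be the $p$-th power map, which identifies $\bT/C_p$ with~$\bT$.  Restriction
$\rho^* \colon \Sp^{B\bT} \to \Sp^{B\bT}$ is then left adjoint to
$(-)^{hC_p}$.  By a \emph{cyclotomic spectrum} we mean an object $X \in
\Sp^{B\bT}$ with an equivariant map $\varphi \colon X \to X^{tC_p}$.  These
form a presentably symmetric monoidal stable $\infty$-category, in which
colimits and tensor products are formed on underlying spectra~\cite{NS18}.
A spectrum such as~$s$ is given the trivial cyclotomic structure.  The
functor $\THH$ from $\bE_1$-rings to cyclotomic spectra is symmetric
monoidal and preserves geometric realizations.

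\section{Frobenius fixed points} \label{sec:fixed}

We rely on the following three results.

\begin{recollection} \label{rec:basic} \
\begin{enumerate}
\item[(a)] If a finite group~$H$ acts on a $T(n)$-local spectrum~$Y$, then
$L(Y^{tH}) = 0$ \cite[Theorem~1.5]{Kuh04}.  Hence $Y^{hH} \hot Y' \simeq (Y
\hot Y')^{hH}$ for every spectrum~$Y'$.
\item[(b)] For $X \in \Sp^{B\bT}$ there is a natural map $\can \colon
X^{h\bT} \to X^{t\bT}$ with fiber $\Sigma X_{h\bT}$, and a natural map $G
\colon X^{t\bT} \to (X^{tC_p})^{h\bT}$ such that $G \circ \can$ is induced
by $X^{hC_p} \to X^{tC_p}$.  Both are lax symmetric monoidal, and $G$ is a
$p$-adic equivalence for $X$ bounded below \cite[\S I.4,
Lemma~II.4.2]{NS18}.
\item[(c)] The functor $\TC/p$, and hence also $L\TC$, preserves all
colimits of connective cyclotomic spectra \cite[Theorem~2.7]{CMM21}.
\end{enumerate}
\end{recollection}

If a functor~$F$ to $\Sp_{T(n)}$ preserves colimits of connective
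cyclotomic spectra, or of connective $\bT$-spectra, then
\begin{equation} \label{eq:assembly}
Y \hot F(X) \simeq F(Y \otimes X)
\end{equation}
for each connective spectrum~$Y$, because $Y$ is built from~$\bS$ by
colimits.

\begin{lemma} \label{lem:cover}
Let $B$ be a $T(n)$-local spectrum with trivial action, let $b =
\tau_{\ge0} B$, and let $H \subset \bT$ be a closed subgroup.  Then
$L(b^{hH}) \simeq B^{hH}$ and $L(b^{tH}) \simeq L(B^{tH})$.  The latter
vanishes if $H$ is finite.
\end{lemma}

\begin{proof}
Let $Q = \tau_{<0} B$.  Then $Q^{hH}$ is bounded above and $Q_{hH}$ is a
colimit of bounded above spectra.  Both are $T(n)$-acyclic, hence so is
$Q^{tH}$.  The last claim is Recollection~\ref{rec:basic}(a).
\end{proof}

\begin{definition} \label{def:TCt}
For a bounded below cyclotomic spectrum~$X$ let
\begin{align*}
\TC(X) &:= \eq\bigl( \varphi^{h\bT} \,,\, G \circ \can \colon
	X^{h\bT} \longto (X^{tC_p})^{h\bT} \bigr) \\
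\TC^t(X) &:= \eq\bigl( \varphi^{t\bT} \,,\, \can \circ G \colon
	X^{t\bT} \longto (X^{tC_p})^{t\bT} \bigr) \,.
\end{align*}
After $p$-completion, the first is the usual topological cyclic homology
\cite[Theorem~II.4.10]{NS18}.  The maps~$\can$ for $X$ and $X^{tC_p}$ induce
a lax symmetric monoidal transformation $\TC \to \TC^t$.  We call~$X$
\emph{tame} if $L(X^{tC_p}) = 0$.
\end{definition}

\begin{lemma} \label{lem:tame}
If $X$ is tame then $L(\can \circ G)$ is an equivalence, so that
$L\TC^t(X)$ is the equalizer of the identity and
\[
\phi := L(\can \circ G)^{-1} \circ L(\varphi^{t\bT}) \colon
	L(X^{t\bT}) \longto L(X^{t\bT}) \,.
\]
Moreover, the following square is a pullback, with horizontal fibers $L
\Sigma X_{h\bT}$.
\[
\xymatrix{
L\TC(X) \ar[r] \ar[d] & L\TC^t(X) \ar[d] \\
L(X^{h\bT}) \ar[r]^-{\can} & L(X^{t\bT})
}
\]
\end{lemma}

\begin{proof}
The map $LG$ is an equivalence by Recollection~\ref{rec:basic}(b).  The map
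$\can \colon (X^{tC_p})^{h\bT} \to (X^{tC_p})^{t\bT}$ has $T(n)$-acyclic
fiber $\Sigma (X^{tC_p})_{h\bT}$, so its localization is an equivalence.
Up to a shift, this localization is also the map between the vertical
fibers of the square.
\end{proof}

For any bounded below~$X$ the spectrum $(s \otimes X)^{tC_p}$ is a module
over $s^{tC_p}$.  Hence $s \otimes X$ is tame, by Lemma~\ref{lem:cover}.

\begin{definition} \label{def:Phi}
Let $\Phi(X) := L\TC^t(s \otimes X)$.  This is an exact and lax symmetric
monoidal functor from bounded below cyclotomic spectra to $\Sp_{T(n)}$.  The
unit of~$s$ gives a lax symmetric monoidal transformation $L\TC \to \Phi$.
\end{definition}

\begin{proposition} \label{prop:Phi}
Let $X$ and $X'$ be bounded below cyclotomic spectra.
\begin{enumerate}
\item[(a)] There is a natural pullback square
\[
\xymatrix{
L\TC(X) \ar[r] \ar[d] & \Phi(X) \ar[d] \\
(LX)^{h\bT} \ar[r] & L((LX)^{t\bT})
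}
\]
with horizontal fibers $L\Sigma X_{h\bT}$.  In particular, $L\TC(X) \simeq
\Phi(X)$ if $LX = 0$.
\item[(b)] $\Phi$ preserves colimits of connective cyclotomic spectra.
\item[(c)] If the Frobenius map of~$X'$ is equivariantly null-homotopic,
then $\Phi(X \otimes X') = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\bS \to s$ is a $T(n)$-equivalence, Recollection~\ref{rec:basic}(c)
and~\eqref{eq:assembly} show that $L\TC(X) \to L\TC(s \otimes X)$ is an
equivalence.  Take the square of Lemma~\ref{lem:tame} for $s \otimes X$, and
compose its lower row with the map induced by $s \otimes X \to L(s \otimes
X) \simeq LX$.  This does not change the horizontal fiber, which proves~(a).

By~(a), $\Phi(X)$ is the cofiber of a natural map $L\Sigma X_{h\bT} \to
L\TC(X)$.  Both functors preserve colimits of connective objects, which
proves~(b).

In~(c), the Frobenius map of $s \otimes X \otimes X'$ factors through the
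tensor product of the three Frobenius maps.  Hence $\phi$ is null-homotopic
and $\phi - 1$ is an equivalence.
\end{proof}

\begin{definition} \label{def:P}
Let $B$ be a $T(n)$-local $\bE_\infty$-ring, and give $b = \tau_{\ge0} B$
the trivial cyclotomic structure.  By Lemma~\ref{lem:cover}, $b$ is tame and
$L(b^{t\bT}) \simeq L(B^{t\bT})$.  We define
\[
\cP(B) := L\TC^t(b) \simeq \eq\bigl( \phi \,,\, \id \colon
	L(B^{t\bT}) \longto L(B^{t\bT}) \bigr) \,.
\]
The natural map $b \to \TC(b)$ makes $\cP(B)$ an $\bE_\infty$ $B$-algebra.
The Frobenius map of~$b$ factors through the inflation map $b \to b^{hC_p}$,
so $\phi$ extends the endomorphism of $B^{h\bT}$ induced by $B\rho \colon
B\bT \to B\bT$.  Note that $\cP(L\bS) = \Phi(\bS)$.
\end{definition}

\begin{proposition} \label{prop:basechange}
The natural $\bE_\infty$-ring map $B \hot \cP(L\bS) \to \cP(B)$ is an
equivalence.
\end{proposition}

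\begin{proof}
The map factors as
\[
b \hot \Phi(\bS) \longto \Phi(b) = L\TC^t(s \otimes b) \longto L\TC^t(b) \,.
\]
The first map is an equivalence by Proposition~\ref{prop:Phi}(b).  The
second is induced by the multiplication $s \otimes b \to b$, which is a
$T(n)$-equivalence between tame spectra with trivial cyclotomic structure.
It induces an equivalence on $L\Sigma(-)_{h\bT}$, and also on $L\TC$
by~\eqref{eq:assembly}.  Now apply Lemma~\ref{lem:tame}.
\end{proof}

Let $E$ be the Lubin--Tate spectrum of the height~$n$ Honda formal group
over~$\bF_q$, where $q = p^n$, and let $\fm \subset E_0$ be the maximal
ideal.  Choose a coordinate $x \in E^0(B\bT)$ with $[p](x) \equiv x^q$
modulo~$\fm$.  An $E_0$-module is \emph{pro-free} if it is the $\fm$-adic
completion of a free module.

\begin{proposition} \label{prop:PE}
We have $\pi_0 \cP(E) = E_0$, while $\pi_{-1} \cP(E)$ is the cokernel of
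$\phi - 1$ on $E_0((x))^\wedge_\fm$, with $\phi(x) = [p](x)$.  This cokernel
is pro-free on $1$ and the $x^{-j}$ with $j\ge1$ and $q \nmid j$.
\end{proposition}

\begin{proof}
On $E$-modules, $L$ is derived $\fm$-adic completion.  Hence $L(E^{t\bT})$
is even, and its $\pi_0$ is the pro-free module $M = E_0((x))^\wedge_\fm$.
The $E_0$-algebra map~$\phi$ takes each power series $f(x)$ to $f([p](x))$,
so on $M/\fm = \bF_q((x))$ it is $f \mapsto f^q$.  Here $\phi - 1$ is
bijective on $x\bF_q[[x]]$ and zero on~$\bF_q$.  On $x^{-1}\bF_q[x^{-1}]$ it
is injective, and the $x^{-j}$ with $q \nmid j$ form a basis for its
cokernel.  A map of pro-free modules that is injective modulo~$\fm$ is split
injective with pro-free cokernel \cite[Appendix~A]{HS99}.  Apply this first
to $E_0 \to M$, and then to $\phi - 1 \colon M/E_0 \to M$.
\end{proof}

\begin{remark}
Modulo~$\fm$ this is the Artin--Schreier complex, which calculates the
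Galois cohomology of the local field $\bF_q((x))$ with
$\bF_q$-coefficients.
\end{remark}

\section{Frobenius lifts and free rings} \label{sec:free}

\begin{definition} \label{def:lift}
A \emph{Frobenius lift} on $Z \in \Sp^{B\bT}$ is an equivariant map $\psi
\colon \rho^* Z \to Z$, cf.~\cite[\S IV.3]{NS18}.  Its adjoint determines a
cyclotomic structure $Z \to Z^{hC_p} \to Z^{tC_p}$, and the resulting
functor from pairs $(Z, \psi)$ to cyclotomic spectra preserves colimits.
The forgetful functor $(Z, \psi) \mapsto Z$ has the left adjoint
\[
\Fr(W) := \bigoplus_{j\ge0} (\rho^j)^* W \,,
\]
whose Frobenius lift is the inclusion of the summands with $j\ge1$.  This
inclusion is also a map of pairs $\iota \colon \Fr(\rho^* W) \to \Fr(W)$.
\end{definition}

For each pair $(Z, \psi)$ there is a cofiber sequence
\begin{equation} \label{eq:resolution}
\Fr(\rho^* Z) \xrightarrow{\ \iota - \Fr(\psi)\ } \Fr(Z) \longto (Z, \psi) \,.
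\end{equation}
Indeed, maps from the cofiber to $(Z', \psi')$ form the fiber of
\[
\Map(Z, Z') \longto \Map(\rho^* Z, Z') \,, \qquad
f \longmapsto \psi' \circ \rho^* f - f \circ \psi \,,
\]
and this fiber is the space of maps of pairs $(Z,\psi) \to (Z',\psi')$.

For the rest of this section we fix a connective cyclotomic spectrum~$X$ and
set
\[
\Psi(W) := \Phi(X \otimes \Fr(W))
\]
for connective $W \in \Sp^{B\bT}$.  By Proposition~\ref{prop:Phi}(b), the
functor~$\Psi$ preserves colimits.

\begin{lemma} \label{lem:null}
Let $f \colon W \to W'$ be a map of connective $\bT$-spectra.  Suppose that
the underlying spectrum of~$W'$ is finite, and that $Lf$ is equivariantly
null-homotopic.  Then $\Psi(f)$ is null-homotopic.
\end{lemma}

\begin{proof}
Since $W$ is connective, the composite of~$f$ with $W' \to \tau_{\ge0} LW'$
is equivariantly null-homotopic.  It therefore suffices to show that $\Psi$
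inverts both maps in
\[
W' \longto s \otimes W' \longto \tau_{\ge0}(L\bS \otimes W')
	\simeq \tau_{\ge0} LW' \,.
\]
For the first map this follows from~\eqref{eq:assembly}.  The cofiber~$Q$ of
the second map is connective.  It is also bounded above, because $W'$ is
finite and so $(\tau_{<0} L\bS) \otimes W'$ is bounded above.  Hence $Q$ has
a finite Postnikov filtration with layers $\Sigma^i H\pi_i Q$ for $i\ge0$.
These have trivial action, as $B\bT$ is simply connected.
By~\eqref{eq:assembly} we get $\Psi(\Sigma^i H\pi_i Q) \simeq \Sigma^i
H\pi_i Q \hot \Psi(\bS) = 0$.  Thus $\Psi(Q) = 0$.
\end{proof}

\begin{definition} \label{def:nulldiagonal}
A finite pointed CW complex~$Y$ has \emph{null diagonal} if $L\Sigma^\infty$
takes the diagonal $\Delta_Y \colon Y \to Y^{\wedge p}$ to a null-homotopic
map in $\Sp_{T(n)}^{BC_p}$.
\end{definition}

\begin{lemma} \label{lem:diagonal-exists}
Let $M$ be a finite spectrum of type $\ge n$.  Every sufficiently high
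suspension of~$M$ is equivalent to $\Sigma^\infty Y$ for some~$Y$ with null
diagonal.
\end{lemma}

\begin{proof}
We may assume that $M = \Sigma^\infty Y_0$ for a finite pointed CW
complex~$Y_0$.  Let $U = L(M^{\otimes p})$, let $\lambda$ be the reduced
real regular representation of~$C_p$, and let $a \colon S^0 \to S^\lambda$
be the inclusion.  The diagonal of~$Y_0$ defines a class $\delta \in \pi_0
(DM \otimes U)^{hC_p}$.  The diagonal of~$S^N$ is the $N$-fold suspension
of~$a^N$, so the diagonal of $S^N \wedge Y_0$ corresponds to
\[
a^N \delta \in \pi_0 (S^{N\lambda} \otimes DM \otimes U)^{hC_p} \,.
\]
The colimit of these groups along~$a$ is $\pi_0(DM \otimes U^{tC_p})$.

The spectrum $U^{tC_p}$ is $L_n^f$-local, since $L_n^f$ is smashing, and it
is $T(n)$-acyclic by Recollection~\ref{rec:basic}(a).  Hence $DM \otimes
U^{tC_p}$ is $L_n^f$-local and $T(i)$-acyclic for all $i \le n$, so it is
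zero.  It follows that $a^N \delta = 0$ for all large~$N$.
\end{proof}

\begin{lemma} \label{lem:diagonal-powers}
Suppose that $Y$ has null diagonal.
\begin{enumerate}
\item[(a)] Each finite wedge of copies of~$Y$ has null diagonal.
\item[(b)] For each $k\ge1$, the functor $L\Sigma^\infty$ takes the
inclusion $(Y^{\wedge pk})^{C_p} \subset Y^{\wedge pk}$ to a null-homotopic
map in $\Sp_{T(n)}^{BC_{pk}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite wedge has the form $Y \wedge Y'$, with diagonal $\Delta_Y \wedge
\Delta_{Y'}$.  This proves~(a).

The inclusion in~(b) is $\Delta_Y^{\wedge k}$, with the action restricted
along $C_{pk} \subset C_p \wr \Sigma_k$.  Since $L\Sigma^\infty$ is
symmetric monoidal, it takes this map to the image of $L\Sigma^\infty
\Delta_Y$ under the $k$-th tensor power functor
\[
\Sp_{T(n)}^{BC_p} \longto \Sp_{T(n)}^{B(C_p \wr \Sigma_k)} \,.
\]
This functor preserves the zero object, hence also the maps that factor
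through it.
\end{proof}

We write $\bS\langle Y \rangle$ for the free $\bE_1$-ring on the spectrum
$\Sigma^\infty Y$.

\begin{proposition} \label{prop:free}
If $Y$ has null diagonal, then the unit induces an equivalence
\[
\Phi(X) \overset{\simeq}\longto \Phi(X \otimes \THH(\bS\langle Y \rangle)) \,.
\]
\end{proposition}

\begin{proof}
We have $\bS\langle Y \rangle = \Sigma^\infty \Pi$ for the pointed monoid
$\Pi = \bigvee_{k\ge0} Y^{\wedge k}$.  By \cite[\S7]{HM97}, see also
\cite[\S IV.3]{NS18}, $\THH(\Sigma^\infty \Pi)$ is the suspension spectrum
of the pointed cyclic bar construction $N = N^{\mathrm{cy}}(\Pi)$.  Its
cyclotomic structure comes from the Frobenius lift
\[
\psi \colon \rho^* N \cong N^{C_p} \subset N
\]
given by the diagonal and edgewise subdivision.  Counting factors of~$Y$
splits~$N$ as a wedge of $\bT$-spaces~$N_k$.  Here $N_0 = S^0$ and
\[
N_k \cong (\bT \times \Delta^{k-1})_+ \wedge_{C_k} Y^{\wedge k}
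	\simeq \bT_+ \wedge_{C_k} Y^{\wedge k}
\]
for $k\ge1$.  The last map contracts the simplex to its barycenter, and is a
$\bT$-homotopy equivalence.  Thus $\THH(\bS\langle Y \rangle) \simeq \bS
\oplus Z$ with $Z = \bigoplus_{k\ge1} \Sigma^\infty N_k$, and we must show
that $\Phi(X \otimes Z) = 0$.

On the $k$-th summand, $\psi$ is given by $\psi_k \colon \rho^* N_k \cong
N_{pk}^{C_p} \subset N_{pk}$.  Up to $\bT$-homotopy equivalence, this
inclusion is obtained by applying $\bT_+ \wedge_{C_{pk}} (-)$ to $(Y^{\wedge
pk})^{C_p} \subset Y^{\wedge pk}$.  Hence $L\Sigma^\infty \psi_k$ is
equivariantly null-homotopic, by Lemma~\ref{lem:diagonal-powers}(b).  Since
$N_{pk}$ is a finite complex, Lemma~\ref{lem:null} shows that
$\Psi(\Sigma^\infty\psi_k)$ is null-homotopic.  As $\Psi$ preserves sums,
$\Psi(\psi) \colon \Psi(\rho^* Z) \to \Psi(Z)$ is null-homotopic as well.

Now apply $\Phi(X \otimes -)$ to~\eqref{eq:resolution}.  We find that
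$\Phi(X \otimes Z)$ is equivalent to the cofiber of $\Phi(X \otimes \iota)$.
By~\eqref{eq:resolution} again, this cofiber is $\Phi(X \otimes (Z,0))$,
where $(Z,0)$ has the zero Frobenius lift.  It vanishes by
Proposition~\ref{prop:Phi}(c).
\end{proof}

\section{The fiber square} \label{sec:square}

\begin{construction} \label{con:R}
Choose a finite spectrum~$V$ of type~$n$ and a $v_n$ self-map $v \colon
\Sigma^d V \to V$ with $d>0$ \cite{HS98}.  By
Lemma~\ref{lem:diagonal-exists}, after replacing~$v$ by an iterate we may
assume that $\Sigma^d V \otimes DV \simeq \Sigma^\infty Y$, where $Y$ has
null diagonal.  Let $\alpha \colon \Sigma^\infty Y \to \bS$ be adjoint
to~$v$.  The maps $\alpha$ and~$0$ extend to $\bE_1$-ring maps, and we
define a connective $\bE_1$-ring~$R$ by the following pushout of
$\bE_1$-rings.
\[
\xymatrix{
\bS\langle Y \rangle \ar[r]^-{\alpha} \ar[d]_-{0} & \bS \ar[d] \\
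\bS \ar[r] & R
}
\]
\end{construction}

\begin{proposition} \label{prop:R}
The ring~$R$ is $T(n)$-acyclic.  For connective $\bE_1$-rings~$A$ there are
natural equivalences
\[
\Phi(\THH(A)) \overset{\simeq}\longto \Phi(\THH(A \otimes R))
	\overset{\simeq}\longleftarrow L\TC(A \otimes R) \,.
\]
\end{proposition}

\begin{proof}
By construction, the composite of~$\alpha$ with the unit of~$R$ is
null-homotopic.  By adjunction, so is the composite of~$v$ with $V \to R
\otimes V$.  Hence the $R$-module map $R \otimes v$ is null-homotopic, and
$R \otimes v^{-1} V = 0$.  It follows that $\THH(A \otimes R)$ is
$T(n)$-acyclic.  The right-hand map is thus an equivalence, by
Proposition~\ref{prop:Phi}(a).

The pushout~$R$ is the geometric realization of the two-sided bar
construction
\[
[q] \longmapsto R_q = \bS \amalg \bS\langle Y \rangle^{\amalg q} \amalg \bS
	\simeq \bS\langle Y \vee \dots \vee Y \rangle \,,
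\]
where $\amalg$ is the coproduct of $\bE_1$-rings.  By
Lemma~\ref{lem:diagonal-powers}(a) and Proposition~\ref{prop:free}, each
unit map $\bS \to R_q$ induces an equivalence on $\Phi(\THH(A) \otimes
\THH(-))$.  This functor preserves geometric realizations of connective
rings, by Proposition~\ref{prop:Phi}(b).  Hence the left-hand map is an
equivalence.
\end{proof}

\begin{recollection} \label{rec:purity}
Let $n\ge2$.  The purity theorem \cite{LMMT24, CMNN24} says that $L\K$
inverts each $\bE_1$-ring map that is a $T(n-1) \oplus T(n)$-equivalence.
For connective~$A$, the cyclotomic trace $L\K(A) \to L\TC(A)$ is an
equivalence.  This follows from~\cite{DGM13} and Mitchell's vanishing
theorem, see \cite[\S4]{LMMT24}.
\end{recollection}

\begin{theorem} \label{thm:square}
Let $n\ge2$.  For connective $\bE_1$-rings~$A$ there is a natural
equivalence
\[
\Phi(\THH(A)) \simeq L\K(L_{T(n-1)} A)
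\]
under $L\K(A)$, which is an equivalence of $\bE_\infty$-rings if $A$ is an
$\bE_\infty$-ring.  In particular, $L\K(L_{T(n-1)} \bS) \simeq \cP(L\bS)$.
For all $\bE_1$-rings~$A$ there is a natural pullback square as in
Theorem~\ref{thm:C}.
\end{theorem}

\begin{proof}
Let $A$ be connective and set $A' = \tau_{\ge0} L_{T(n-1)} A$.  Then $A'$ is
$T(n)$-acyclic, and $A \to A'$ is a $T(n-1)$-equivalence.  Consider the
commutative diagram
\[
\xymatrix{
& L\K(A) \ar[r]^-{\simeq} \ar[d] \ar[dl]
	& L\TC(A) \ar[r] \ar[d] & \Phi(\THH(A)) \ar[d] \\
L\K(L_{T(n-1)} A) & L\K(A') \ar[l]_-{\simeq} \ar[r]^-{\simeq}
	& L\TC(A') \ar[r]^-{\simeq} & \Phi(\THH(A')) \rlap{\,.}
}
\]
The marked maps are equivalences by Recollection~\ref{rec:purity} and
Proposition~\ref{prop:Phi}(a).  Proposition~\ref{prop:R} and the cyclotomic
trace identify the right-hand vertical map with $L\K(A \otimes R) \to L\K(A'
\otimes R)$.  This is an equivalence by purity, since $A \otimes R \to A'
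\otimes R$ is a $T(n-1)$-equivalence between $T(n)$-acyclic rings.  This
gives the asserted equivalence.  If $A$ is an $\bE_\infty$-ring, then the
displayed diagram is one of $\bE_\infty$-rings.

For connective~$A$, the pullback square is now that of
Proposition~\ref{prop:Phi}(a) with $X = \THH(A)$.  For general~$A$, the map
$\tau_{\ge0} A \to A$ is a $T(n-1) \oplus T(n)$-equivalence, so it induces
equivalences at all four corners.
\end{proof}

\begin{remark}
For $n=1$ the same argument gives $\Phi(\THH(A)) \simeq L_{K(1)} \TC(\pi_0
A)$ for connective~$A$.  Take $A' = H\pi_0 A$.  In place of purity, use that
$L_{K(1)} \K$ inverts $\pi_0$-isomorphisms between connective
$K(1)$-acyclic rings~\cite{LMMT24}, so that $L_{K(1)} \TC$ does the same
by~\cite{DGM13}.  This recovers the square for $\TC$ in~\cite{DR}, and
extends it to $p=2$.
\end{remark}

\section{Real and complex topological $K$-theory} \label{sec:ko}

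From here on we take $n=2$.

\begin{recollection} \label{rec:cyclotomic} \
\begin{enumerate}
\item[(a)] The infinite cyclotomic extension~$R_m^f$ of $L_{T(m)} \bS$ is a
$T(m)$-local $\bE_\infty$-ring with $\bZ_p^\times$-action~\cite{CSY24}.  We
have $R_1^f \simeq \KU^\wedge_p$, with the action by Adams operations.
There is a surjective character $\chi \colon \bG \to \bZ_p^\times$ such that
$L_{K(2)} R_2^f \simeq E^{h\ker\chi}$, with the residual action.  On the
automorphism group of the formal group, $\chi$ is the determinant, i.e., the
reduced norm.  See \cite{Wes17}, \cite[\S5]{CSY24} and
\cite[\S1.3]{BMCSY25}.
\item[(b)] Cyclotomic redshift \cite[Theorem~B]{BMCSY25}, applied to the
commutative ring $L_{T(1)} \bS$, gives a $\bZ_p^\times$-equivariant
equivalence of $\bE_\infty$-rings
\[
L\K(\KU^\wedge_p) \simeq R_2^f \hot L\K(L_{T(1)} \bS) \,.
\]
\item[(c)] For $p=2$ we have $L\K(\KO^\wedge_2) \simeq
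(L\K(\KU^\wedge_2))^{h\{\pm1\}}$ \cite[Corollary~4.16]{CMNN24}.
\item[(d)] At every prime, $L_2^f \TC(\ell) \simeq L_2 \TC(\ell)$
\cite[Theorem~6.6.4]{HRW}.  Here $\ell$ is the connective Adams summand,
which is $\ku_{(2)}$ for $p=2$.
\end{enumerate}
\end{recollection}

\begin{lemma} \label{lem:ideal}
The $K(2)$-local spectra form a localizing $\hot$-ideal in $\Sp_{T(2)}$,
which is the kernel of a colimit-preserving functor to spectra.  It contains
$L\K(\KU^\wedge_p)$.
\end{lemma}

\begin{proof}
Let $V$ be a finite spectrum of type~$2$, and let $C$ be the fiber of
$\bS_{(p)} \to L_2 \bS$.  Recall that $L_2^f$ and~$L_2$ are smashing, that
$V \otimes LN \simeq V \otimes L_2^f N$, and that $V \otimes L_{K(2)} N
\simeq V \otimes L_2 N$.  Hence $V \otimes (-) \colon \Sp_{T(2)} \to \Sp$ is
conservative, preserves colimits, and takes $N \hot N'$ to $V \otimes N
\otimes N'$.  It follows that $N \in \Sp_{T(2)}$ is $K(2)$-local if and only
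if $C \otimes V \otimes N = 0$, which proves the first claim.

By Recollection~\ref{rec:cyclotomic}(d), the ideal contains $L\TC(\ell)
\simeq L\K(\ell)$.  It therefore contains every $T(2)$-local module over
this ring, including $L\K(\KU^\wedge_p)$.
\end{proof}

\begin{theorem} \label{thm:ko}
At every prime there are equivalences of $\bE_\infty$-rings
\[
L\TC(\ku) \simeq L\K(\ku) \simeq L\K(\KU) \simeq \cP(E^{h\bG^0}) \,,
\]
and for $p=2$ there are equivalences of $\bE_\infty$-rings
\[
L\TC(\ko) \simeq L\K(\ko) \simeq L\K(\KO) \simeq \cP(E^{h\bG^1}) \,.
\]
The same holds if the four topological $K$-theory spectra are replaced by
their $p$-completions.
\end{theorem}

\begin{proof}
Passing to connective covers or to $p$-completions does not change $T(1)
\oplus T(2)$-localizations.  By Recollection~\ref{rec:purity} it therefore
suffices to identify $L\K(\KU^\wedge_p)$ and $L\K(\KO^\wedge_2)$.
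Recollection~\ref{rec:cyclotomic}(a,b) and Theorem~\ref{thm:square} give
$\bZ_p^\times$-equivariant $\bE_\infty$-ring maps
\begin{equation} \label{eq:KU}
L\K(\KU^\wedge_p) \simeq R_2^f \hot \cP(L\bS)
	\longto E^{h\bG^0} \hot \cP(L\bS) \,.
\end{equation}
The second map is a $K(2)$-equivalence.  Its source and target are
$K(2)$-local by Lemma~\ref{lem:ideal}, so it is an equivalence.  The target
is $\cP(E^{h\bG^0})$ by Proposition~\ref{prop:basechange}.

For $p=2$ we pass to homotopy fixed points for $\{\pm1\} \cong \bG^1/\bG^0$.
Using Recollections~\ref{rec:cyclotomic}(c) and~\ref{rec:basic}(a), and then
\cite[Theorem~4]{DH04}, we obtain
\[
L\K(\KO^\wedge_2) \simeq (E^{h\bG^0})^{h\{\pm1\}} \hot \cP(L\bS)
	\simeq E^{h\bG^1} \hot \cP(L\bS) \simeq \cP(E^{h\bG^1}) \,. \qedhere
\]
\end{proof}

\begin{theorem} \label{thm:range}
Let $p=2$, and let $X$ be the $2$-completion of $\K(\ko)$ or of $\TC(\ko)$.
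The highest nonzero homotopy group of the cofiber of $X \to L_2^f X$ lies in
degree~$0$.  If $V$ is a finite spectrum of type $\ge2$ with cells in
dimensions $\le d$, then
\[
V_k X \longto V_k LX \cong V_k \cP(E^{h\bG^1})
\]
is bijective for $k>d$.  For $V = A(1)$ and $k = d = 6$ it is not
surjective.
\end{theorem}

\begin{proof}
Let $Q$ be the cofiber.  Its homotopy groups are $2$-power torsion.  We use
three results from~\cite{AKAR}, namely their theorem on telescopic
complexity in~\S7 and their Theorems~A and~C.
\begin{enumerate}
\item $Q$ is bounded above.
\item $A(1)_* \TC(\ko)$ has a degreewise finite filtration, compatible with
a $v_2^{32}$ self-map, whose associated graded is free over $\bF_2[v_2^4]$
on generators in stems $\le 30$.  One generator, $v_2^3 \lambda'_1
\lambda_2$, lies in stem~$30$.
\item $A(1)_k \K(\ko) \cong A(1)_k \TC(\ko)$ for $k\ge4$.
\end{enumerate}
The map $A(1)_* X \to A(1)_* L_2^f X$ inverts $v_2^{32}$, and $|v_2^4| =
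24$.  By~(2) and~(3) it is injective in degrees $\ge4$, bijective in degrees
$\ge7$, and not surjective in degree~$6$.  Hence the highest nonzero group
of $A(1)_* Q$ lies in degree~$6$.

Let $\pi_m Q$ be the highest nonzero homotopy group of~$Q$.  The top cell of
$A(1)$ has dimension~$6$, and is attached to the unique $5$-cell by a map of
degree~$2$.  By the Atiyah--Hirzebruch spectral sequence, $A(1)_* Q$
vanishes above degree $m+6$, and $A(1)_{m+6} Q$ is the nonzero kernel of~$2$
on $\pi_m Q$.  Hence $m=0$.

It follows that $V_k Q = 0$ for $k>d$.  Since $V \otimes L_2^f X \simeq V
\otimes LX$, the remaining claims follow from Theorem~\ref{thm:ko}.
\end{proof}

\begin{theorem} \label{thm:morava}
For $p=2$ there is a $\bG$-equivariant isomorphism
\[
E^\vee_* \K(\ko) \cong \Map^c(\bG/\bG^1, \pi_* \cP(E)) \,,
\]
where $\bG$ acts diagonally on the continuous functions and $\pi_* \cP(E)$
is given by Proposition~\ref{prop:PE}.  At every prime the same holds for
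$\ku$ and~$\bG^0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:ideal}, Theorem~\ref{thm:ko} and
Proposition~\ref{prop:basechange} there are equivariant equivalences
\[
L_{K(2)}(E \otimes \K(\ko)) \simeq E \hot E^{h\bG^1} \hot \cP(L\bS)
	\simeq (E \hot E^{h\bG^1}) \hot_E \cP(E) \,.
\]
By \cite[Theorem~2]{DH04} we have $\pi_*(E \hot E^{h\bG^1}) \cong
\Map^c(\bG/\bG^1, E_*)$.  Both factors have pro-free homotopy, so the
homotopy of their tensor product is the completed tensor product of their
homotopy groups.  This gives the stated formula.  The proof for~$\ku$ is the
same.
\end{proof}

\section{Cyclotomic completion} \label{sec:telescope}

By~\eqref{eq:KU} and Lemma~\ref{lem:ideal}, every $\Phi(\bS)$-module becomes
$K(2)$-local after tensoring with~$R_2^f$.  We shall apply this to one
explicit module.  Let
\[
\cA := \colim_j \, (L\bS)^{hC_{p^j}}
\]
be the colimit along the inflation maps for the surjections $\rho \colon
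C_{p^{j+1}} \to C_{p^j}$, and let $\bar\cA$ be the cofiber of the unit $L\bS
\to \cA$.

\begin{proposition} \label{prop:module}
Let $Z = \Fr(D\bT_+)$.  There is a cofiber sequence
\[
\Phi(Z) \longto \bar\cA \longto \Sigma^{-1} L\bS \,.
\]
\end{proposition}

\begin{proof}
For bounded below $W \in \Sp^{B\bT}$ there is a natural cofiber sequence
\[
O(W) := L\Sigma W_{h\bT} \longto H(W) := L((s \otimes W)^{h\bT})
	\longto P(W) := L((s \otimes W)^{t\bT}) \,.
\]
Let $e \colon s \otimes W \to (s \otimes \rho^* W)^{hC_p}$ be the adjunction
unit, and let $e'$ be its composite with the map to $(s \otimes \rho^*
W)^{tC_p}$.  As in Lemma~\ref{lem:tame}, we can form the natural maps
\begin{align*}
\theta = L(e^{h\bT}) &\colon H(W) \longto H(\rho^* W) \\
\theta = L(\can \circ G)^{-1} \circ L((e')^{t\bT})
	&\colon P(W) \longto P(\rho^* W) \,.
\end{align*}
They commute with~$\can$ by Recollection~\ref{rec:basic}(b), and so induce a
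natural map $\theta \colon O(W) \to O(\rho^* W)$.  For a pair $(Z, \psi)$,
composing $\theta$ with~$\psi$ gives an endomorphism~$\phi$ of the cofiber
sequence $O(Z) \to H(Z) \to P(Z)$.  On $P(Z)$ it is the map of
Lemma~\ref{lem:tame}.  Writing $(-)_\phi$ for the cofiber of $\phi - 1$, we
obtain a cofiber sequence
\begin{equation} \label{eq:OH}
\Phi(Z) \longto O(Z)_\phi \longto H(Z)_\phi \,.
\end{equation}

The forgetful map $H(Z) \to LZ$ induces an equivalence $H(Z)_\phi \simeq
(LZ)_\psi$, as in the proof of \cite[Proposition~IV.3.4]{NS18}.  To see
this, it suffices to show that $\phi - 1$ is an equivalence on the fiber of
$U^{h\bT} \to U$, for $U = (s \otimes Z)/p$.  The Frobenius lift acts on the
Postnikov tower of~$U$, and the fiber preserves limits.  We may therefore
replace~$U$ by an Eilenberg--Mac\,Lane spectrum on a group~$\pi$ with $p^2
\pi = 0$.  Then $\phi$ acts on $H^{2i}(B\bT; \pi)$ by $p^i \psi$, which is
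nilpotent for $i>0$.

Now take $Z = \Fr(W)$.  Since $O$ preserves sums and $\phi$ shifts the
summands,
\[
O(Z)_\phi \simeq \colim_j \, O((\rho^j)^* W)
	\qquad\text{and}\qquad (LZ)_\psi \simeq LW \,,
\]
where the colimit is formed along~$\theta$.  On the term $j=0$, the second
map in~\eqref{eq:OH} is the composite $O(W) \to H(W) \to LW$.

Finally take $W = D\bT_+$.  Then $(\rho^j)^* W = D(\bT/C_{p^j})_+$ is
coinduced from~$C_{p^j}$.  By Lemma~\ref{lem:cover}, the value of~$P$ on it
is $L(s^{tC_{p^j}}) = 0$, and the values of $O$ and~$H$ are both
$(L\bS)^{hC_{p^j}}$.  The map~$\theta$ on~$H$ is restriction along~$B\rho$,
i.e., inflation.  Thus the second map in~\eqref{eq:OH} is a map $\cA \to
LD\bT_+$ under~$L\bS$.  The unit of $LD\bT_+$ has cofiber $\Sigma^{-1}
L\bS$, and the result follows.
\end{proof}

The passage from an acyclic space to $\ku$-modules in the next proof is
modeled on an argument of Bousfield~\cite{Bou99}.

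\begin{lemma} \label{lem:CP}
Let $\cD$ be a presentably symmetric monoidal stable $\infty$-category such
that $\cE = \End(\one)$ is $T(2)$-local.  For a pointed space~$X$, write
$\langle X \rangle = \Sigma^\infty X \otimes \one \in \cD$.  If $\langle
\CP^\infty \rangle \simeq \Sigma^{-1} \one$, then $\cD = 0$.
\end{lemma}

\begin{proof}
We first construct an acyclic space.  Choose an odd prime $l \ne p$, and let
$\tau$ be the cyclic permutation of $\Sigma^2 (\CP^\infty)^{\wedge l}$.  Let
$X$ be the mapping telescope of the self-map $1 - \tau$ of this space.  An
even permutation acts as the identity on $(\Sigma^{-1} \one)^{\otimes l}$,
up to homotopy, so $\langle X \rangle = 0$.  On the other hand, $\tilde
H_*(X; \bZ_{(p)})$ is the summand of $\tilde H_*(\Sigma^2
(\CP^\infty)^{\wedge l}; \bZ_{(p)})$ complementary to the
$\tau$-invariants.  It is nonzero, free and concentrated in even degrees.
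Hence $\ku_{(p)} \otimes \Sigma^\infty X$ is a free $\ku_{(p)}$-module, with
a summand $\Sigma^{2m} \ku_{(p)}$ for some $m\ge1$.

Since $X$ is connected,
\[
\Map(\Sigma^\infty X, gl_1 \cE) \simeq \Map_*(X, \Omega^\infty \cE)
	\simeq \Map_{\cD}(\langle X \rangle, \one) \simeq * \,.
\]
The connective spectra~$M$ with $\Map(M, gl_1 \cE) \simeq *$ are closed
under colimits and retracts.  They therefore include $\ku_{(p)} \otimes
\Sigma^\infty X$ and $\Sigma^{2m+1} \ku_{(p)}$.  Let $r = m+1$.  The
Picard spectrum $pic(\cD)$ deloops $gl_1 \cE$, and its homotopy groups are
$p$-local in degrees $\ge2$.  It follows that the composite
\begin{equation} \label{eq:J}
\Sigma^{2r} \ku = \tau_{\ge 2r} \ku \longto \ku
	\overset{J}\longto pic(\Sp) \longto pic(\cD)
\end{equation}
is null-homotopic.

Next, let $a_0 = 0$ and choose distinct positive integers $a_1, \dots, a_r$
prime to~$p$.  The equations $\sum_{i=0}^r c_i a_i^e = 0$ for $0 \le e < r$,
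with $0^0 = 1$, have a nonzero integer solution.  Here $c_0 \ne 0$, since
the Vandermonde matrix of $a_1, \dots, a_r$ is nonsingular.  The equations
say that the polynomial $\sum_i c_i z^{a_i}$ is divisible by $(z-1)^r$.  If
$\gamma$ is the tautological line bundle over $B\bT = \CP^\infty$, then the
virtual bundle $\sum_i c_i \gamma^{a_i}$ lifts to $\tau_{\ge 2r} \ku$.
By~\eqref{eq:J}, its associated local system of spheres becomes trivial
in~$\cD$.

For $i\ge1$, the $a_i$-th power map $S^\gamma \to S^{\gamma^{a_i}}$ becomes
an equivalence in~$\cD$, because its degree is prime to~$p$.  Moreover, $c_1
+ \dots + c_r = -c_0$.  With $N = |c_0| > 0$ we conclude that $\langle
S^{N\gamma} \rangle \simeq \langle S^{2N} \rangle$ in $\cD^{B\bT}$.  Taking
colimits over~$B\bT$ gives
\[
\langle \CP^\infty/\CP^{N-1} \rangle
	\simeq \Sigma^{2N} \langle \CP^\infty_+ \rangle \,.
\]

All three terms of the cofiber sequence
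\[
\langle \CP^{N-1}_+ \rangle \longto \langle \CP^\infty_+ \rangle
	\longto \langle \CP^\infty/\CP^{N-1} \rangle
\]
are dualizable, and the last two have the same Euler characteristic.  By
additivity~\cite{May01}, the Euler characteristic~$N$ of the first term is
zero in $\pi_0 \cE$.  A rationally trivial $\bE_\infty$-ring is
$K(2)$-acyclic \cite[Theorem~2.1]{MNN15}, and a $K(2)$-acyclic ring is
$T(2)$-acyclic \cite[Lemma~2.3]{LMMT24}.  Hence $\cE = 0$ and $\cD = 0$.
\end{proof}

\begin{theorem} \label{thm:telescope}
At every prime, $R_2^f$ is $K(2)$-local.  The Bousfield localization of
$\Sp_{T(2)}$ with respect to~$R_2^f$, i.e., cyclotomic completion, is equal
to $L_{K(2)}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:ideal}, the $K(2)$-local objects form an accessible
localizing ideal in the $\infty$-category of $T(2)$-local $R_2^f$-modules.
Let $\cD$ be the symmetric monoidal localization that annihilates precisely
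this ideal.  It embeds fully faithfully in the module category, so its
mapping spectra are $T(2)$-local.  We must show that $\cD = 0$.

Since $\Phi$ is lax symmetric monoidal, the spectrum $\Phi(Z)$ of
Proposition~\ref{prop:module} is a module over $\Phi(\bS) = \cP(L\bS)$.
By~\eqref{eq:KU}, $R_2^f \hot \Phi(Z)$ is a module over $L\K(\KU^\wedge_p)$,
so it is $K(2)$-local by Lemma~\ref{lem:ideal}.  Hence $R_2^f \hot \bar\cA$
becomes equivalent to $\Sigma^{-1} \one$ in~$\cD$.

For finite abelian $p$-groups~$C$, with Pontryagin dual~$C^*$, the
height~$2$ chromatic Fourier transform is a natural equivalence of
$R_2^f$-algebras
\[
R_2^f \hot \Sigma^\infty BC^*_+ \simeq (R_2^f)^{hC}
	\simeq R_2^f \hot (L\bS)^{hC} \,.
\]
See \cite[Theorem~A]{BCSY24} and the discussion following it, applied to the
$\bZ$-module spectrum $\Sigma C^*$.  The second equivalence is
Recollection~\ref{rec:basic}(a).  The surjections $C_{p^{j+1}} \to C_{p^j}$
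are dual to the inclusions $\bZ/p^j \subset \bZ/p^{j+1}$, and $B\bZ/p^\infty
\to \CP^\infty$ is a $p$-adic equivalence.  Passing to the colimit and then
to the cofiber of the unit, we get
\[
R_2^f \hot \Sigma^\infty \CP^\infty \simeq R_2^f \hot \bar\cA \,.
\]
Thus $\langle \CP^\infty \rangle \simeq \Sigma^{-1} \one$ in~$\cD$, and $\cD
= 0$ by Lemma~\ref{lem:CP}.  This proves that $R_2^f$ is $K(2)$-local.

For each $T(2)$-local spectrum~$Y$, the spectrum $R_2^f \hot Y$ is now
$K(2)$-local.  Since $K(2)_* R_2^f \ne 0$, the K{\"u}nneth formula shows
that it vanishes if and only if $K(2)_* Y = 0$.  The two localizations thus
have the same acyclic objects.
\end{proof}

\end{document}
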